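\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde}

\begin{document}

\title[Sinks of renormalization]{Dynamics of power-law maps:\\
Hyperbolicity is not dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real Fatou conjecture fails for interval maps with symmetric critical
points of real order. For an open set of exponents, the family of compositions
of the maps $|x|^{r_i}+c_i$ contains an open set of infinitely renormalizable
parameters. These parameters are attracted to a periodic sink of the
renormalization operator.
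\end{abstract}

\maketitle

\section{Introduction}

An interval map is \emph{hyperbolic} if its critical points are attracted to
attracting cycles and it is expanding off their basins. Complex bounds
\cite{S,LY,LS} opened the way to the real Fatou conjecture: hyperbolic maps are
dense in the quadratic family \cite{GS,L1}, among real polynomials, and among
smooth interval maps \cite{KSS}. They also led to the hyperbolicity of
renormalization. Its unstable directions make infinitely renormalizable maps
rare; see \cite{L2} for the unimodal case and \cite{Sm2} for multimodal maps of
bounded type.

These theorems require critical points of integer order. The natural class for
the real theory is wider: near a turning point the map has the form
\begin{equation}\label{nonflat}
 \psi(|\phi(x)|^r),
\end{equation}
where $\phi,\psi$ are local diffeomorphisms and $r>1$ is real. It is an old
problem to decide how much survives in this class, see \cite{SS}. Martens
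\cite{M} constructed periodic points of unimodal renormalization for every $r$.
Gorbovickis and Yampolsky \cite{GY} proved hyperbolicity for bounded type and
$r$ close to an even integer. In a recent preprint, Smania \cite{Sm3} proves
that hyperbolic maps are dense in the family $|x|^r+c$ for every $r>1$.

We show that density fails for compositions of such maps. Put
$$F_{r,c}=f_k\circ\dots\circ f_1,\qquad f_i(x)=|x|^{r_i}+c_i .$$

\begin{thm}\label{main}
There are an integer $k$ and a non-empty open set
$\Omega\subset(1,\infty)^k\times\R^k$ such that all maps $F_{r,c}$,
$(r,c)\in\Omega$, are infinitely renormalizable with the same periodic
combinatorics. Their critical orbits are bounded, and none converges to a
cycle. In particular, for an open set of exponents $r$, hyperbolic maps are not
dense in the family $c\mapsto F_{r,c}$.
\end{thm}

The reason is that renormalization can lose all its unstable directions.

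\begin{thm}\label{sink}
For these exponents the renormalization operator has an attracting periodic
orbit. Its basin contains the maps of Theorem \ref{main} and is open for $C^2$
perturbations of the diffeomorphic parts of these maps.
\end{thm}

So the phenomenon is not confined to a particular family.

\begin{cor}\label{robust}
Let $(r,c)\in\Omega$. Suppose that a map is sufficiently $C^2$-close to
$F_{r,c}$ away from the critical points, and has near each of them the form
\eqref{nonflat}, with sufficiently close exponent and $C^2$-close $\phi,\psi$.
Then it is infinitely renormalizable.
\end{cor}

The proof starts with a postcritically finite map at which transversality
fails, a \emph{fold}. By tuning the $k$ exponents near a fold we can annihilate
$k$ coefficients of the characteristic determinant of a periodic orbit of
renormalization. This alone does not give a sink, because the nonlinearity of a
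renormalized map feeds back into its critical values. What we need is a
periodic orbit with $k$ expanding eigenvalues $z_1,\dots,z_k$ whose next
eigenvalue satisfies
\begin{equation}\label{key}
 |z_1\cdots z_{k+1}|<|z_1\cdots z_k|^{-10}.
\end{equation}
Most of the paper is devoted to \eqref{key}. The derivative of renormalization
is compact, so its distant eigenvalues are very small. We transfer their
smallness to $z_{k+1}$ by a finite sequence of tangencies.

Several ideas are borrowed. Compositions of unimodal maps are the setting of
Smania's multimodal renormalization \cite{Sm1}. Long renormalizations near the
Chebyshev map appear in \cite{EEW}. Creating sinks from tangencies goes back to
Newhouse \cite{N}, and \eqref{key} is a form of the dissipativity condition of
Palis and Viana \cite{PV}. Eigenvalues are averaged in the absence of domination
in \cite{BDP,BB}. There the dynamical system may be perturbed at will. Here it
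has only $k$ parameters, and all other freedom has to come from the
combinatorics. For Lorenz maps, Martens and Winckler \cite{MW} found the opposite
anomaly, an excess of unstable directions.

The paper is organized as follows. In \S\ref{prelim} we set up the
renormalization operator. Three main lemmas are stated in \S\ref{outline}, and
the theorems are deduced from them. The fold is constructed in \S\ref{fold}. In
\S\ref{jets} we show that inverse branches near the Chebyshev map satisfy no
algebraic relations, and in \S\ref{tang} we use this to produce tangencies. The
remaining two main lemmas are proved in \S\ref{proofs}.

\medskip\noindent{\it Remark.} In our examples $8<r_1<9$ and the other exponents
are close to $1$. We do not settle the case of equal exponents, or the case when
all exponents are at least $2$. The proof does not use \cite{Sm3}.

\section{Preliminaries}\label{prelim}

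\subsection{Notation}
The index $i$ runs over $\mathbb Z/k$. We let $f_i$ act from a copy $L_{i-1}$ of
the real line to another copy $L_i$, and write $F$ for the return map to any of
these lines. The maps are given in the form
$$h_i(f_i(x))=|x|^{r_i},\qquad h_i(x)=a_i+x+\eta_i(x),\qquad
 \eta_i(x)=\sum_{m\ge1}\eta_{i,m}x^{m+1}.$$
Thus the inverse branches of $f_i$ are $\pm h_i^{1/r_i}$. The normalization
$h_i'(0)=1$ can always be achieved by rescaling the lines, since $\prod r_i>1$.

The tuple $\eta$ belongs to the Hardy space $\HH$ of the disk $|x|<2\rho$. We
take $\rho$ so large that all the fixed intervals and disks below lie in
$|x|<\rho/4$. We write $h=(a,\eta)$ and $\Pi=\{a:|a_i|<\rho/2\}$. A map with
$\eta=0$ is \emph{pure}; it corresponds to $F_{r,-a}$. A pair $(i,m)$ is called
a \emph{mode}.

Quantities depending on $(r,h)$, including logarithms of absolute values, are
extended holomorphically to complex neighborhoods. So uniform estimates and
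limits may be differentiated.

\subsection{Renormalization}
A \emph{step} $s$ is a choice, for each $i$, of an inverse branch of an iterate
of $F$ near $0\in L_i$ which takes $0$ close to the critical value of $f_i$. Its
\emph{length} $|s|$ is the total number of iterates. Compose this branch with
$h_i$, and write the result as
$$\xi_i+d_iG_i(x),\qquad G_i(x)=x+\sum_{m\geq1} G_{i,m}x^{m+1}.$$
Define $\lambda_i$ and $A_i>0$ by $d_i\lambda_i=|\lambda_{i-1}|^{r_i}=1/A_i$.
Rescaling each $L_i$ by $\lambda_i$ brings the transition maps between
neighborhoods of the critical points to the normal form
$R_sh=(\tl a,\tl\eta)$, where
\begin{equation}\label{R}
 \tl a_i=A_i\xi_i,\qquad \tl\eta_{i,m}=\lambda_i^mG_{i,m}.
\end{equation}
A \emph{word} $W$ is a finite sequence of steps, and $R_W$ is the corresponding
composition.

The numbers $D_i=-\log|d_i|$, $w_i=-\log|\lambda_i|$, $v_i=\log A_i$ satisfy
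\begin{equation}\label{scales}
 w_i=v_{i+1}/r_{i+1},\qquad D_i=v_i-w_i .
\end{equation}
Hence $v$ and $w$ are obtained from $D$ by invertible matrices with positive
entries.

We will use two families of steps, the regular steps and the fold steps. In each
family the branches are univalent on a fixed disk, for $(r,h)$ in a fixed
complex neighborhood. Apart from boundedly many factors they are compositions of
uniform contractions. So the $G_i$ are uniformly bounded near $0$, and
$\operatorname{Re}w_i\asymp|w_i|\asymp|s|$. It follows that $1/A_i$,
$\|\tl\eta\|$ and the trace norm of $d\tl\eta$ are $O(e^{-c|s|})$, and that
\begin{equation}\label{da}
 d\tl a_i=A_i\bigl(d\xi_i+O(e^{-c|s|})\bigr)\quad\text{whenever }\tl a\in\Pi .
\end{equation}

\subsection{Trace class operators}
Let $L$ be a trace class operator with eigenvalues $|z_1|\ge|z_2|\ge\dots$. Put
$$V_l(L)=\log|z_1\cdots z_l|,\qquad \tau_l(L)=\operatorname{tr}\Lambda^lL .$$
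The sequence $V_l\in[-\infty,\infty)$ is concave, $V_l/l\to-\infty$, and each
$V_l$ is continuous in $L$. We use the following standard facts \cite{GK}, in
which $\|\cdot\|_1$ is the trace norm. First,
$\det(1+zL)=\prod(1+zz_l)=\sum\tau_lz^l$ and
$\|\Lambda^lL\|_1\le\|L\|_1^l/l!$. Second,
\begin{equation}\label{resolvent}
 |\det(1+zL)|\;\|(1+zL)^{-1}\|\le\sum_{l\ge0}\|\Lambda^lL\|_1|z|^l .
\end{equation}
Jensen's formula gives
\begin{equation}\label{jensen}
 e^{V_l}t^l\le\sum_{j\ge0}|\tau_j|\,t^j\qquad(t>0).
\end{equation}

\begin{lem}\label{products}
Let $B$ be of trace class, and let $L_N$ be a product of $N$ uniformly bounded
operators and one operator of uniformly bounded trace norm. Suppose that for
each $\eps>0$ all but boundedly many factors are $\eps$-close to $B$. Then for
every $\kappa\in\R$ and every set $Z$ of indices,
$$\limsup\frac1N\log\sum_{l\in Z}\|\Lambda^lL_N\|_1e^{l\kappa N}
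 \le\sup_{l\in Z}\,(V_l(B)+l\kappa).$$
\end{lem}

\begin{proof}
For a single $l$, use a norm in which $\Lambda^lB$ has norm close to its
spectral radius $e^{V_l}$. Since $\|\Lambda^l\cdot\|^{1/l}$ does not increase
with $l$, the terms with $l\ge M$ are bounded by $(Ce^{N(\kappa+b)})^l/l!$ for
any $b>V_M/M$. They are negligible when $M$ is large.
\end{proof}

\subsection{Chebyshev maps}
Define $\beta_i>0$ by $\beta_{i-1}^{r_i}=2\beta_i$. The \emph{Chebyshev map} is
the pure map with $a_i=\beta_i$. Both branches of its $f_i$ cover
$[-\beta_i,\beta_i]$. Let $T$ be the branch of $F^{-1}$ with all signs positive.
Its fixed point $\beta_i$ persists for nearby maps. Put
$\xi_i^\infty=h_i(-\beta_i)$, and let $Q=\partial\xi^\infty/\partial a$ at the
Chebyshev map.

\begin{lem}\label{Q}
The matrix $Q$ and its principal Schur complements have positive diagonal and
negative off-diagonal entries. The principal minors of $Q$ are positive, the
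minors whose row and column sets differ in one element are non-zero, and
$Q^{-1}$ has positive entries.
\end{lem}

\begin{proof}
Put $\alpha_i=\delta a_i/\beta_i$ and $b_i=\delta\beta_i/\beta_i$. Varying
$\beta_{i-1}^{r_i}=\beta_i+a_i$ gives $b_{i-1}=(b_i+\alpha_i)/2r_i$. So
$b=P\alpha$, where $P$ has positive entries and row sums less than $1$, and $Q$
is conjugate to $1-P$ by a positive diagonal matrix. Gaussian elimination
preserves the property of having negative off-diagonal entries and positive row
sums. Finally, $(1-P)^{-1}=\sum P^n$.
\end{proof}

Let $k\geq3$, and fix $r^0$ with $8<r^0_1<9$ and $1<r^0_i<4/3$ for $i\ne1$. The
following objects are chosen on each line $L_i$; we omit the index. A
\emph{loop} is an inverse branch of an iterate of the Chebyshev map $F$ which
maps $[-\beta,\beta]$ into its interior. Given a finite set $\Gamma$ of loops,
take a symmetric open interval $J\Subset(-\beta,\beta)$ which contains their
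images and meets $T(J)$. Let $\mathbb D$ be the disk with diameter $J$. By the
Schwarz Lemma for slit planes (see \cite[\S2.2]{LY}), the loops map $\mathbb D$
compactly into itself, and $T$ does the same on a disk containing $\mathbb D$ and
$\beta$. This persists for nearby $(r,h)$.

Compositions of loops from $\Gamma$ are called \emph{strings}. A string $\gamma$
has an attracting fixed point with multiplier $\mu_\gamma$. Put
$\chi_\gamma=-\log|\mu_\gamma|$, and define $\chi_T$ likewise. For an infinite
string $\omega=\cdots\circ\gamma_2\circ\gamma_1$, let $G_\omega$ be the limit of
the maps $\gamma_n\circ\dots\circ\gamma_1$, normalized by affine postcomposition
to be $x+O(x^2)$.

\begin{lem}\label{loops}
The set $\Gamma$ can be chosen so that:
\begin{enumerate}
\item $\Gamma=-\Gamma$, and $\Gamma$ contains loops $\gamma_0$ and
$\gamma_0\circ T$;
\item as functions of $r$ on Chebyshev maps, $\chi_T$ and the $\chi_\gamma$,
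$\gamma\in\Gamma$, have $1$-jets at $r^0$ which span $\R^{k+1}$, and some ratio
$\chi_\gamma/\chi_{\gamma'}$ is as $C^1$-close to $r_2/r_3$ as we wish;
\item two of the maps $G_\omega$ have different Schwarzian derivatives.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma_{l,n}$ be the loop which applies $T^n$ and then has only positive
signs, except for one negative sign on entering $L_l$. It passes at distance
$\asymp e^{-n\chi_T}$ from the critical value of $f_l$. Hence
$\chi_{\gamma_{l,n}}=n\chi_T/r_l+O(1)$, uniformly for complex $r$ near $r^0$. The
$1$-jets of $1,1/r_1,\dots,1/r_k$ are independent, and (2) follows.

If $\omega$ starts with $\gamma_{l,n}$, then the Schwarzian of $G_\omega$ for the
Chebyshev map is asymptotic to $(1-r_l^{-2})/2(\beta-x)^2$ as $x\to\beta$. Taking
$l=1,2$ gives (3). To get (1), enlarge $\Gamma$.
\end{proof}

\subsection{Regular steps}\label{regular}
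A step is \emph{regular} if its branches are $-T^{n_i}\circ\gamma_i$, where the
$\gamma_i$ are strings and $n_i\ge n_0$. Regular steps are defined on a
neighborhood $\UU$ of the Chebyshev map $(r^0,\beta,0)$, of the form
$|r-r^0|<\delta$, $|a-\beta|<C\delta$, $\|\eta\|<\delta$. There
$\xi=\xi^\infty+O(e^{-cn_0})$.

A regular step is \emph{ordered} if $A_i>KA_{i+1}$ for $1\le i<k$ at all real
points of $\UU$. A word is regular, or ordered, if all its steps are.

Consider the cone $v_1>v_2>\dots>v_k>v_1/r_1$. By \eqref{scales}, all $D_i$ are
positive in it. It contains vectors $v'$ and $v''$ for which, respectively,
\begin{equation}\label{extremes}
 w_i<w_k\ \text{ for all }i\ne k,\qquad w_i>6w_k\ \text{ for all }i\neq k .
\end{equation}
Indeed, take $v_2,\dots,v_k$ close to $v_1/r_1$ in the first case, and close to
$v_1$ in the second. Fix a convex subcone $\KK$ with compact base whose interior
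contains $v'$ and $v''$. The vector $v$ of a step varies over $\UU$ by
$O(\delta|s|)$. So, for small $\delta$, every sufficiently long step with
$v\in\KK$ at one real point of $\UU$ is ordered.

The constants are chosen in this order: $\Gamma$ and $\KK$, then $\delta$ small,
then $K$ and $n_0$ large.

\begin{lem}\label{markov}
Given a regular word, $\tl a\in\Pi$ and $\|\eta\|<\delta$, there is a unique $a$
such that $(a,\eta)$ follows the word within $\UU$ and exits with first
coordinate $\tl a$. This orbit is holomorphic in $(r,\tl a,\eta)$.

The regular steps form a uniformly hyperbolic full shift. Its unstable manifolds
are graphs over $\Pi$, $O(e^{-cn_0})$-close to the pure maps. Its stable
manifolds are graphs over the ball $\|\eta\|<\delta$. In particular, each regular
word $O$ has a unique fixed point $h_O$, with exactly $k$ expanding eigenvalues.
\end{lem}

\begin{proof}
For one step, $\xi=\tl a/A$ is a small perturbation of the equation
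$\xi^\infty=0$, which is solvable for $a$ by Lemma \ref{Q}. The partial
derivatives of the map $(\tl a,\eta)\mapsto(a,\tl\eta)$ are $O(e^{-cn_0})$,
except for $\partial a/\partial\eta$, which is bounded. So this map is a uniform
contraction in a norm $\max(|a|,C\|\eta\|)$. Apply the contraction principle to
finite and infinite sequences.
\end{proof}

We write $V_l(O)$ for $V_l(DR_O(h_O))$. It depends on $r$.

\section{Outline of the proof}\label{outline}

\subsection{Main lemmas}

\begin{lem}[A fold]\label{foldlem}
For some $k\ge3$ there is a pure map $(r^0,a^0)$, with $8<r_1^0<9$ and
$1<r^0_i<4/3$ for $i\ne1$, which has the following properties.
\begin{enumerate}
\item All critical values land on a repelling fixed point of $F$, and each
critical point has a backward orbit converging to it. These orbits do not pass
through critical points.
\item For nearby maps let $\xi_i^*=h_i(y_i)$, where $y_i$ is the continuation of
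the critical value of $f_i$ as a preimage of the fixed point. On pure maps
$\xi^*$ is a submersion. Its zero set $\MM$ has analytic coordinates
$(r_2,\dots,r_k,t)$, with $t=0$ at $(r^0,a^0)$, and the determinant of
$Q^*=\partial\xi^*/\partial a$ has the sign of $t$.
\item On $\CC=\{t=0\}$ we have $dr_1\ne0$, and $\ker Q^*$ is spanned by a vector
with two entries of opposite signs.
\end{enumerate}
\end{lem}

A \emph{fold step} follows the backward orbits in (1), makes a prescribed large
number of turns at the fixed point for each $i$, and then follows the critical
orbits backwards. As the numbers of turns grow, $\xi\to\xi^*$.

We use this $r^0$ in \S\ref{prelim}, and regard $\CC$ as a small piece of a
hypersurface through $r^0$ in the space of exponents. We may assume that the
ratio in Lemma \ref{loops}(2) has non-zero differential along $\CC$. Call $r$
\emph{irrational} if all its coordinates are. Such points are dense in $\CC$.

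\begin{lem}[Dissipation]\label{dissip}
There are $r\in\CC$ and an ordered word $O$ with $V_{k+1}(O)<-10V_k(O)$.
\end{lem}

\begin{lem}[Vanishing of traces]\label{nil}
Let $O$ be an ordered word, $r\in\CC$, and $\eps>0$. There is a word $E$,
consisting of regular steps and one long fold step, with the following property.
For every $N\ge1$ there are exponents $r^N$, $|r^N-r|<\eps$, and a real fixed
point $h^N$ of $R_O^N\circ R_E$ at which $\tau_1=\dots=\tau_k=0$.
\end{lem}

\subsection{Proof of the main results}

\noindent{\it Proof of Theorems \ref{main} and \ref{sink}.}
Take $O$ and $r$ from Lemma \ref{dissip}. Choose $b$ and $\eps$ so that
$V_k(O)<b$ and $V_{k+1}(O)<-10b$ on the closed $\eps$-neighborhood of $r$. Apply
Lemma \ref{nil}, and pass to a subsequence along which $r^N$ converges. Put
$\mathcal R=R_O^N\circ R_E$, $L=D\mathcal R(h^N)$ and $X=e^{bN}$. The constants
below do not depend on $N$.

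{\it The sink.} By Lemmas \ref{markov} and \ref{products}, for large $N$
$$\sum_{l\ge0}2^l\|\Lambda^lL\|_1\le X,\qquad
 \sum_{l>k}2^l\|\Lambda^lL\|_1\le1/2 .$$
Since $\tau_1=\dots=\tau_k=0$, we get $|\det(1+zL)|\ge1/2$ for $|z|\le2$. By
\eqref{resolvent} and Cauchy's estimate, $\|L^n\|\le2X\,2^{-n}$. So $h^N$ is a
sink.

{\it The basin contains pure maps.} Near the orbit, the derivatives of $R_O^n$,
$n\le N$, are $O(e^{b'n})$ for some $b'<b$. Hence $\mathcal R$ is holomorphic and
bounded on the ball of radius $1/X$ about $h^N$. Its nonlinear part at $h^N+u$ is
therefore $O(X^2\|u\|^2)$. The norm $\sup_n2^n\|L^nu\|$ lies between $\|u\|$ and
$2X\|u\|$, and $L$ halves it. It follows that the basin contains the ball of
radius $cX^{-4}$.

By Lemma \ref{markov} there is a pure map $h$ such that $R_O^Nh$ has the same
$a$-coordinate as $h^N$. Compare its orbit with the last $N$ blocks of the
periodic orbit. Their difference lies in the backward invariant stable cone.
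Except for boundedly many blocks, both orbits are as close as we wish to $h_O$,
and the direction of their difference is as close as we wish to the stable
subspace of $h_O$. The spectral radius on this subspace is less than $e^{-10b}$.
Thus $\|R_O^Nh-h^N\|=O(X^{-10})$, and for large $N$ the map $R_O^Nh$ belongs to
the basin. Fix such an $N$. The same holds for all nearby $(r,h)$, and this
defines $\Omega$.

{\it Periodic intervals.} A map in the basin can be renormalized indefinitely,
and all its renormalizations have critical values in $(-\rho,\rho)$. One iterate
of $R_sh$ within $(-\rho,\rho)$ represents several iterates of $h$ within
$(-\rho,\rho)$. Therefore the critical orbits of $h$, and of each of its
renormalizations, stay in $(-\rho,\rho)$ forever.

The convex hulls of the critical orbits in the lines $L_i$ form an invariant
system of intervals. Those of $R_sh$, scaled by the $\lambda_i$, are periodic
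intervals of $h$. Their intermediate images stay a definite distance from the
critical points, so they miss the central intervals. Hence all the intervals of
the cycle are disjoint. By induction, the critical orbits run through cycles of
disjoint compact intervals with arbitrarily large periods. In particular, they do
not converge to periodic orbits.

{\it Smooth perturbations.} Consider $h+\varrho$, where $h$ is analytic and
$\varrho$ is $C^2$-small on $[-\rho,\rho]$, with $\varrho(0)=\varrho'(0)=0$. The
branches of a step are compositions of uniform contractions. By the chain rule,
$\varrho$ changes $\xi_i$, $D_i$ and $G_i$ (the last in $C^2$) by
$O(|s|\,\|\varrho\|_{C^2})$. Since $\tl\eta_i''(x)=\lambda_iG_i''(\lambda_ix)$,
$$R_s(h+\varrho)=R_sh+\text{const}+\tl\varrho,\qquad
 |\text{const}|\le C_s\|\varrho\|_{C^2},$$
where $\tl\varrho(0)=\tl\varrho'(0)=0$ and
$\|\tl\varrho\|_{C^2}\le C|s|e^{-c|s|}\|\varrho\|_{C^2}
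\le\frac12\|\varrho\|_{C^2}$. Add the constant to the analytic part and repeat.
The non-analytic part decays geometrically. The analytic part is a pseudo-orbit
with small, geometrically decaying errors, so it converges to the orbit of the
sink. \qed

\medskip\noindent{\it Proof of Corollary \ref{robust}.}
The first cycle of intervals of $F_{r,c}$ contains $k$ critical points. Use the
maps $\phi$ from \eqref{nonflat} as coordinates near them. The $k$ transition maps
of the perturbed map are then diffeomorphisms composed with powers of $|x|$.
After rescaling they form a small $C^2$ perturbation of the first renormalization
of $F_{r,c}$, and the last argument applies. \qed

\section{A fold}\label{fold}

We prove Lemma \ref{foldlem} by studying Thurston's pull-back map (compare
\cite{MT}) on configurations of four points $P_0<P_1<P_2<P_3$, with gaps
$(p,q,s)$.

To \emph{unfold} a configuration at one of its ends with exponent $r$, take the
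distance $y$ from that end as a coordinate, and retain four of the six points
$\pm y^{1/r}$ coming from the other three points. A \emph{doubling} retains both
preimages of the nearest point, and the preimages of the other two on their
original side. With exponent $1$ it doubles the end gap.

Fix integers $1\ll b\ll m$ and perform the following $k=2m+6$ unfoldings. Their
exponents are $r_1,r_k,r_{k-1},\dots,r_2$, in this order.
\begin{itemize}
\item[(a)] Unfold at the left end, retaining the negative preimages of $P_1,P_2$
and the positive preimages of $P_2,P_3$. The gaps become $(q',2p'+q',s')$, where
$\theta=1/r_1$ and
$$p'=p^\theta,\quad q'=(p+q)^\theta-p^\theta,\quad
 s'=(p+q+s)^\theta-(p+q)^\theta.$$
\item[(b)] Make $m$ doublings at the left end.
\item[(c)] Make $m+4-b$ doublings at the right end.
\item[(d)] Unfold at the left end, retaining both preimages of the last two
points.
\item[(e)] Make $b$ doublings at the right end.
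\end{itemize}
If the final configuration is similar to the initial one, then after rescaling
and orienting the lines we get a pure map with four marked points on each line.
The marked set is forward invariant. It contains the critical values, and it does
not contain the critical points. Each $f_i$ maps the convex hull of the marked
points onto the next hull, and its critical point lies inside the hull.

\subsection{Combinatorics}
Label a marked point by the index of the $P_j$ to which it is mapped. After (a),
(b), (c), (d) the labels are $2123$, $1123$, $1122$, $2222$, and (e) does not
change them. So all critical values land on the fixed point $P_2$.

Under $F$ the middle gap covers the first two gaps, and the end gaps cover the
third. The open gaps contain no critical values of $F$. Hence the inverse branch
fixing $P_2$ is defined on $(P_1,P_3)$, and it maps this interval into itself. It
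has positive Schwarzian derivative, so it strictly contracts the hyperbolic metric
of the interval. Thus $P_2$ is repelling and attracts $(P_1,P_3)$ under this
branch. Every critical point can be pulled back through open gaps to $(P_1,P_2)$.
This proves (1).

\subsection{Geometry}
Suppose first that $r_i=1$ for $i\ne1$. The final gaps are
\begin{equation}\label{gaps}
 (2^{m+4-b}s',\ \ 2^{m+1}q'+4p'+2q',\ \ 2^{m+4}s').
\end{equation}
Normalize the gaps to be $(\alpha,x,1)$. As $m\to\infty$, the pull-back map
converges with all derivatives to $(\alpha,x)\mapsto(2^{-b},q'/8s')$. The fixed
points of the limit are given by $\alpha=2^{-b}$ and $\varphi=8$, where
$$\varphi(x,r_1)=\frac{(\alpha+x)^\theta-\alpha^\theta}
 {x\,\bigl((\alpha+x+1)^\theta-(\alpha+x)^\theta\bigr)} .$$
This is the mean of $y^{\theta-1}$ over $[\alpha,\alpha+x]$ divided by its mean
over $[\alpha+x,\alpha+x+1]$. In particular $\partial\varphi/\partial r_1>0$.

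Let $8\le r_1\le9$. We have
$$\varphi\ge\theta(\alpha+x)^{\theta-1},\qquad
 \varphi\ge r_1\Bigl(1-\Bigl(\frac\alpha{\alpha+x}\Bigr)^\theta\Bigr),$$
and $\varphi=r_1(1-\alpha^\theta x^{-\theta}+O(1/x))$ as $x\to\infty$. Fix $b$
large. The two inequalities show that $\varphi>9$ for small $x$, and that
$\varphi(x,9)>8$ for all $x$. The expansion shows that $\varphi(x,8)<8$ for large
$x$, and that $\varphi\to r_1$ at infinity. So there is a largest $r_1\in(8,9)$
for which $\varphi=8$ has a solution $x^*$. Near this solution the equation
defines $r_1$ as an analytic function of $x$, with a strict local maximum at
$x^*$.

Now take $m$ large, and then $r'=(r_2,\dots,r_k)$ close to $(1,\dots,1)$. By the
Implicit Function Theorem, the fixed points form a non-degenerate manifold $\MM$
with coordinates $(x,r')$, on which $r_1=\Theta(x,r')$. The function
$\partial_x\Theta$ changes sign near $x^*$. By the Weierstrass Preparation
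Theorem, over some open set of $r'$ with all $r_i>1$ its zeros are analytic
functions of $r'$ of constant multiplicity. Choose a zero $x(r')$ of odd
multiplicity, and put $t=\pm(x-x(r'))$.

All marked points move analytically with $(r,a)$ as preimages of $P_2$. Therefore
the equation $\xi^*=0$ is equivalent to the fixed point equation, and the same is
true of their linearizations. So $d\xi^*$ has a $k$-dimensional kernel, and
$\xi^*$ is a submersion. Up to a non-vanishing factor, $\det Q^*$ is the Jacobian
$\partial_x\Theta$ of the projection of $\MM$ to the exponents. This gives (2).

Raising the exponent $r_k$ of the first doubling increases the ratio of the first
gap to the last one, with positive derivative. So $\partial\Theta/\partial
r_k\ne0$ in the limit $m\to\infty$, and hence for our parameters. As
$\partial_x\Theta=0$ on $\CC$, we get $dr_1\neq0$ there.

On $\CC$, the kernel of $Q^*$ is spanned by the variation $\delta a$ along $\MM$
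with $\delta x=1$ and $\delta r=0$. By continuity it is enough to find its signs
when $r'=(1,\dots,1)$. Measure lengths in the coordinates of the pure map, so that
\eqref{gaps} equals $(p,q,s)$. Each $a_i$ is the distance from the critical value
in $L_i$ to the critical point. Hence $q'$ and $s'$ are among the $a_i$: they occur
after the first doublings in (b) and (c). By \eqref{gaps},
$$\delta\log s'=\delta\log p,\qquad \delta\log(q'/q)=O(2^{-m}),\qquad
 \delta\log(q/p)=1/x .$$
But $\log(q'/q)$ has negative partial derivatives in both $\log p$ and $\log q$,
bounded away from $0$ independently of $m$. Thus $\delta s'<0<\delta q'$ for large
$m$. Lemma \ref{foldlem} is proved. \qed

\section{Multipliers and jets}\label{jets}

In this section $r$ is irrational and fixed. We consider a real map $h$ in $\UU$
whose critical values lie in $(-\beta_i,0)$, and work on one of the lines. The
first lemma is an infinitesimal form of the rigidity of non-linear repellers with
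given multipliers, which goes back to Liv\v sic and Sullivan.

\begin{lem}\label{livsic}
If a tangent vector $\delta h$ satisfies $\delta\chi_\gamma=0$ for all strings
$\gamma$, then $\delta h=0$.
\end{lem}

\begin{proof}
We first find an analytic vector field $v$ on $J$ such that
\begin{equation}\label{cohom}
 \delta\gamma=v\circ\gamma-\gamma'v
\end{equation}
for all strings. We may work in the Koenigs coordinate of $\gamma_0$, varying with
the map. So $\gamma_0(x)=\mu x$ and $\delta\mu=0$.

Let $\gamma(0)\ne0$. The fixed points $x_n\neq0$ of $\mu^n\gamma$ tend to $0$, and
$\delta x_n$ is the value of $x\,\delta\gamma/(\gamma-x\gamma')$ at $x_n$. The
multipliers are stationary, so
$(\gamma-x\gamma')\,\delta\gamma'+x\gamma''\,\delta\gamma$ vanishes at all $x_n$,
and hence identically. This means that
$\delta\gamma=\kappa_\gamma(\gamma-x\gamma')$ for a constant $\kappa_\gamma$. In
particular $\delta\gamma'(0)=0$.

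The string $-\gamma_0$ does not fix the origin of the Koenigs coordinate. So, by
Lemma \ref{loops}(3), some non-affine string $\gamma_1$ has $\gamma_1(0)\ne0$.
Applying the identity $\delta\gamma'(0)=0$ to $\gamma_1\circ\mu^n\gamma$ gives
$(\kappa_{\gamma_1}-\kappa_\gamma)\,\gamma_1''(\mu^n\gamma(0))=0$ for large $n$.
Hence $\kappa_\gamma=\kappa_{\gamma_1}$, and \eqref{cohom} holds with
$v=\kappa_{\gamma_1}x$. For a string $\gamma$ fixing $0$, it follows from the same
equation for $\gamma_1$ and $\gamma_1\circ\gamma$.

Return to the original coordinate. Equation \eqref{cohom} for $\pm\gamma_0$ shows
that $v$ is odd. For $\gamma_0$ and $\gamma_0\circ T$ it gives the same equation
for $T$ on $J\cap T^{-1}J$. This extends $v$ to $\bigcup T^n(J)$, and by oddness to
$(-\beta,\beta)$. By analytic continuation the equation for $T$ holds between the
critical value and $\beta$. Pulling $v$ back by the factors of $T$, we get
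analytic fields $v_l$ on all the lines, between the critical value and $\beta_l$.
They satisfy
$$r_l\,x^{r_l-1}v_{l-1}(x)=\delta h_l(z)+h_l'(z)v_l(z),\qquad
 x^{r_l}=h_l(z),\ x>0 .$$

Suppose $v_l$ is analytic at the critical value. Then the right side is a power
series in $x^{r_l}$. Since $v_{l-1}$ is analytic at $0$ and $r_l$ is irrational,
$v_{l-1}$ is linear. The assumption holds on our line, so going round the cycle we
get $v_l=\kappa_lx$ for all $l$. The normalization $\delta h_l'(0)=0$ now gives
$\kappa_l=r_l\kappa_{l-1}$. Hence all $\kappa_l$ vanish, and $\delta h=0$.
\end{proof}

Let $Y$ be a finite-dimensional space of tangent vectors at $h$. By Lemma
\ref{livsic}, the differentials $d\chi_\gamma$ span $Y^*$. The next proof uses the
device of finding flows in the closure of a non-solvable pseudogroup, as in
\cite{Na}.

\begin{lem}\label{zariski}
A non-zero polynomial in finitely many of the Taylor coefficients $G_{\omega,m}$
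and of their differentials $dG_{\omega,m}\in Y^*$ is non-zero on an open dense set
of infinite strings $\omega$.
\end{lem}

\begin{proof}
Let $\mathcal A=\R\oplus Y^*$ be the ring of $1$-jets of functions on $Y$. Let
$\mathcal G$ be the group of jets $x+\sum_{m=1}^Mb_mx^{m+1}$ with
$b_m\in\mathcal A$. Let $Z\subset\mathcal G$ be the real Zariski closure of the
set of jets of $G_\omega$, where $\omega$ runs over a given cylinder. We have to
show that $Z=\mathcal G$.

Take $\omega',\omega''$ from Lemma \ref{loops}(3). The nonlinearities and the
Schwarzians of $G_{\omega'}$ and $G_{\omega''}$ differ outside a discrete set. The
limit set of $\Gamma$ is infinite, so there is a string $\gamma_*$ such that they
differ throughout $\overline{\gamma_*(\mathbb D)}$.

Given $\omega$ in the cylinder and a string $\gamma$, let
$\phi_n=\gamma_*\circ\gamma^{n^2}\circ\omega|_n$, where $\omega|_n$ consists of the
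first $n$ loops of $\omega$. The jets of $G_{\omega'\phi_n}$ and
$G_{\omega''\phi_n}$ lie in $Z$ and converge to that of $G_\omega$. They differ by
left composition with
$$H_n=x+b_1d\,x^2+b_2d^2x^3+\dots$$
Here the $b_m\in\mathcal A$ are bounded, the real components of $b_1$ and
$b_2-b_1^2$ are bounded away from $0$, and
$$d=\phi_n'(0)=d_0\bigl(1-n^2d\chi_\gamma+O(n)\bigr)\in\mathcal A,$$
with $d_0\in\R$ exponentially small.

Suppose $d\chi_\gamma\neq0$. Then $H_n$ tends to the identity in the direction of
the vector field $d\chi_\gamma\cdot x^2\partial_x$. So, if a polynomial vanishes on
$Z$, its derivative along this field (acting on the left) vanishes at every
$G_\omega$, and hence on $Z$. Therefore $Z$ is invariant under the flows of
$Y^*x^2\partial_x$.

Compose $H_n$ with such a flow to remove the $Y^*$-component of $b_1d$. The result
tends to the identity in the direction $x^2\partial_x$, so $Z$ is invariant under
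this flow as well. Now remove the quadratic term of $H_n$ altogether. This leaves
$x+(b_2-b_1^2)d^2x^3+O(n^2d_0^3)$, and the same two arguments give invariance under
the flows of $\mathcal Ax^3\partial_x$.

Since $[x^2\partial_x,x^m\partial_x]=(m-2)x^{m+1}\partial_x$, these flows generate
$\mathcal G$.
\end{proof}

The strings on different lines are chosen independently, so the lemma also holds
for polynomials in the data of all $k$ lines.

\section{Tangencies}\label{tang}

\subsection{A homoclinic determinant}\label{det}
Let $O$ be a regular word whose eigenvalues satisfy $|z_l|>|z_{l+1}|$ for some
$l=k+j>k$. Then $\zeta=z_1\cdots z_l$ is a simple dominant real eigenvalue of
$\Lambda^lDR_O(h_O)$. Let $U_O$ and $P_O$ be its eigenvector and eigencovector,
with $P_O(U_O)=1$. On the unstable and stable manifolds of $h_O$ put, respectively,
$$U_h=\lim\zeta^{-N}\Lambda^lDR_O^N(h_{-N})\,U_O,\qquad
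 P_h=\lim\zeta^{-N}P_O\circ\Lambda^lDR_O^N(h),$$
where $h_{-N}$ is the backward orbit of $h$. The orbits converge to $h_O$
exponentially, so the limits exist and are holomorphic in $(r,h)$.

The vector $U_O$ is the exterior product of the tangent $k$-vector of the unstable
manifold and $j$ further vectors. Taking this $k$-vector at $h_{-N}$ instead does
not change the limit. Hence $U_h$ either vanishes or spans an $l$-plane containing
the tangent space of the unstable manifold. Dually, write the stable manifold as
$\vartheta=0$, where $\vartheta=a-a^s(\eta)$. Then
\begin{equation}\label{P}
 P=d\vartheta_1\wedge\dots\wedge d\vartheta_k\wedge p,
\end{equation}
where $p\not\equiv0$ is a holomorphic $j$-form on the ball $\|\eta\|<\delta$. The
pull-back of $P$ by a regular step again has the form \eqref{P}, on the preimage of
the stable manifold.

For a regular word $E$, let $h$ be the point of the unstable manifold which $R_E$
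maps to the stable manifold. The periodic orbit of $R_O^N\circ R_E$ converges
exponentially to the homoclinic orbit of $h$. Along its $N$ blocks $O$, the operator
$\zeta^{-N}\Lambda^lDR_O^N$ tends to $U_h\otimes P_{R_Eh}$. So the trace $\tau_l$ of
this periodic orbit satisfies
\begin{equation}\label{Delta}
 \zeta^{-N}\tau_l\longrightarrow\Delta_E:=P\bigl(\Lambda^lDR_E(h)\,U_h\bigr).
\end{equation}

\subsection{Long steps}\label{long}
Fix $n_i\ge n_0$, infinite strings $\omega_i$, and positive weights
$\sigma_{i,\gamma}$ on finitely many strings $\gamma$, including all of $\Gamma$.
Let $s_n$ be the regular step with
\begin{equation}\label{ray}
 \gamma_i=\gamma_0^{[\sqrt n]}\circ\prod_\gamma\gamma^{[\sigma_{i,\gamma}n]}
 \circ\omega_i|_{[\sqrt n]} .
\end{equation}
Let $x_i\in L_i$ be the fixed point of $\gamma_0$. As $n\to\infty$, uniformly on
$\UU$,
\begin{equation}\label{limits}
 \xi_i\to h_i(-T^{n_i}x_i),\qquad G_i\to G_{\omega_i},\qquad
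 D_i/n\to\sum_\gamma\sigma_{i,\gamma}\chi_\gamma .
\end{equation}
Write $\bar v,\bar w$ for the limits of $v/n,w/n$. By scaling the weights we can give
the last limits in \eqref{limits} any positive values at a given map.

Let $\mathcal W$ be an unstable manifold or the manifold of pure maps. Its
\emph{base point} is the unique point of $\mathcal W$ in $\UU$ at which all
$h_i(-T^{n_i}x_i)$ vanish. Its critical values lie in $(-\beta_i,0)$, so
\S\ref{jets} applies there.

Let $U$ be a continuous field of decomposable $l$-vectors on $\mathcal W$, which at
the base point spans a plane containing $T\mathcal W$. Let $P$ be a field \eqref{P}
on a stable manifold. Define $\Delta_{s_n}$ as in \eqref{Delta}, at the point of
$\mathcal W$ which $R_{s_n}$ maps to that stable manifold.

Give $\eta_{i,m}$ and $d\eta_{i,m}$ the weight $\lambda_i^m$. Let $p_M$ be the part of
weight $\lambda^M$, $M\in\mathbb N^k$, in the Taylor series of $p$ at $0$.

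\begin{lem}\label{asym}
Let $r$ be irrational. Suppose that at the base point the minimum of $M\cdot\bar w$
over $\{M:p_M\ne0\}$ is attained at a single $M$. Add suitable strings with small
weights. Then for an open dense set of $(\omega_i)$, and for generic nearby weights,
$$\Delta_{s_n}=A_1\cdots A_k\,\lambda^Mn^e\,(c+o(1)),\qquad c\ne0,\quad e\geq0 .$$
The constants $c,e$ do not change if one loop in the middle part of \eqref{ray} is
replaced by its negative.
\end{lem}

\begin{proof}
The point at which $\Delta_{s_n}$ is computed tends to the base point. By \eqref{da},
the pull-back of $d\vartheta_i$ is $A_i(d\xi_i+o(1))$, and the $d\xi_i$ are
independent on $T\mathcal W$. So
$$\Delta_{s_n}=A_1\cdots A_k\,(c'+o(1))\;
 p_{\tl\eta}\bigl(d\tl\eta(u_1),\dots,d\tl\eta(u_j)\bigr),\qquad c'\neq0 .$$
Here $u_1,\dots,u_j$ is a basis of the common kernel of these pull-backs in the plane
of $U$. It converges to a basis of a space $Y$.

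Put $\ell_i=d\log|\lambda_i|=O(n)$. By \eqref{R},
$d\tl\eta_{i,m}=\lambda_i^m(dG_{i,m}+mG_{i,m}\ell_i)$. With $G,dG,\ell$ frozen, the last
factor above is holomorphic in $\lambda$ on a fixed polydisk, and is $O(n^j)$ there.
Hence it equals $\lambda^M\bigl(\Phi(G,dG,\ell)+O(e^{-c''n})\bigr)$, where $\Phi$ is the
polynomial defined by $p_M$. This polynomial is non-zero, as one sees by putting
$\ell=0$.

Let $\Phi_e$ be its part of top degree $e$ in $\ell$. By Lemma \ref{zariski}, for an open
dense set of $(\omega_i)$ the polynomial $\Phi_e(G_\omega,dG_\omega,\cdot)$ on $(Y^*)^k$
is non-zero. Add strings until the $d\chi_\gamma$ span $Y^*$ on each line. By
\eqref{scales} and \eqref{limits}, $\lim\ell/n$ is then a surjective linear function of
the weights. So for generic weights $\Phi_e$ does not vanish at it. Changing one loop
affects none of these limits.
\end{proof}

\subsection{Crossing of modes}
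Call $mw_i$ the \emph{order} of the mode $(i,m)$.

\begin{lem}\label{wall}
For each $j\ge1$ there is $v$ in the interior of $\KK$ with the following property.
Exactly two modes share the places $j$ and $j+1$ in the list of modes by increasing
order. They are $(k,m)$ with $m$ odd, and $(i,m')$ with $i\ne k$.
\end{lem}

\begin{proof}
Let $\nu$ be the number of modes $(k,\cdot)$ among the first $j$. Let $\nu',\nu''$ be its
values at generic vectors near $v',v''$. By \eqref{extremes},
$$k\nu'\le j\le\nu''+(k-1)\lfloor(\nu''+1)/6\rfloor .$$
So $\nu''\ge1$. If $\nu'\ge1$ then $\nu''\ge\nu'+2$, for otherwise the right side is at
most $\nu'+1+(k-1)(\nu'-1)<k\nu'$. In both cases there is an odd $m$ with
$\nu'<m\le\nu''$. On a generic segment between the two vectors, take a point where $\nu$
jumps from $m-1$ to $m$.
\end{proof}

\begin{lem}\label{tangency}
Let $O$ be an ordered word with $|z_l|>|z_{l+1}|$ at $r\in\CC$, where $l>k$. For every
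neighborhood of $r$ in $\CC$ there is an ordered word $E$ with the following property.
For all large $N$, the fixed point of $R_O^N\circ R_E$ has $\tau_l=0$ at some point of
this neighborhood.
\end{lem}

\begin{proof}
We may assume that $r$ is irrational. Take $v$ from Lemma \ref{wall} with $j=l-k$. Let
$I^+$ and $I^-$ be the two possible sets of first $j$ modes near $v$. Let
$\partial_{I^\pm}$ be the corresponding coordinate $j$-vectors in $\HH$, and
$\lambda^{M^\pm}$ their weights. The word $E$ will consist of a step $s$ followed by a
step $s'$.

{\it Choice of $s'$.} Apply Lemma \ref{asym} to the field $P$ of \S\ref{det}, the pure
maps, and the two fields
$U=\partial_{a_1}\wedge\dots\wedge\partial_{a_k}\wedge\partial_{I^\pm}$. Use a direction
$\bar v$ in the interior of $\KK$ with rationally independent $\bar w_i$. We get an
ordered step $s'$ for which both determinants are non-zero. Replace $P$ by its pull-back
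under $R_{s'}$. The new form $p$ does not vanish on $\partial_{I^+}$ and $\partial_{I^-}$
at $\eta=0$. This persists for exponents near $r$.

{\it Choice of the base point.} Now let $\mathcal W$ be the unstable manifold of $h_O$,
with the field $U\not\equiv0$ of \S\ref{det}. The functions $\xi_i^\infty$ are local
coordinates on $\mathcal W$. At the base point with $n_i=n^i$, $1\le i\le k$, we have
$-\log|\xi_i^\infty|\asymp n^i$. Along this sequence one monomial of any non-zero
convergent power series dominates the rest. So we can fix the $n_i$ so that $U\ne0$ at
the base point, for all exponents near $r$.

{\it Choice of $s$.} Choose weights so that $\bar v=v$ at the base point. As the exponents
and the base point vary, $m\bar w_k-m'\bar w_i$ becomes a function on $\CC$ which vanishes
at $r$. We can make its differential non-zero. Indeed, it is a non-trivial linear
combination of the limits of the $D_i/n$. On a line which occurs in it, transfer weight
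between the two loops of Lemma \ref{loops}(2), keeping the value at $r$. This changes the
differential by a non-zero multiple of $d(\chi_\gamma/\chi_{\gamma'})$. The latter does not
vanish, because the base points are $O(e^{-cn_0})$-close in $C^1$ to the Chebyshev maps.

So there are irrational $r^+,r^-\in\CC$, as close to $r$ as we wish, at which the first $j$
modes are $I^+$ and $I^-$ respectively. Every term of $p$ contains $j$ distinct
differentials. Hence $M^\pm$ is the unique minimizer required in Lemma \ref{asym} at
$r^\pm$. Apply that lemma at both points, with the same strings and weights. For large $n$
the step $s=s_n$ is ordered, and the sign of $\Delta_E(r^+)\Delta_E(r^-)$ is that of
$c^+c^-\lambda_k^m\lambda_i^{m'}$.

Replacing one loop on the line $L_k$ by its negative changes the sign of $\lambda_k$, and
of no other $\lambda_i$. Since $m$ is odd, we can make the product negative. By
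\eqref{Delta}, for large $N$ the trace $\tau_l$ vanishes on an arc joining $r^-$ to $r^+$.
\end{proof}

\section{Proofs of the Main Lemmas}\label{proofs}

\subsection{Proof of Lemma \ref{dissip}}
Fix $M>k+1$. Call a real vector $(b_k,\dots,b_M)$ \emph{attainable} if there are $r\in\CC$,
an ordered word $O$ and $\nu>0$ such that $V_l(O)<\nu b_l$ for $k\le l\le M$. We claim that
a vector stays attainable when one entry $b_l$, $k<l<M$, is replaced by
$\bar b=(b_{l-1}+b_{l+1})/2$.

If $|z_l|=|z_{l+1}|$, then $V_l=(V_{l-1}+V_{l+1})/2$ and there is nothing to prove.
Otherwise choose $\kappa$ such that
$$|z_{l+1}|<e^{-\kappa}<|z_l|,\qquad V_{l-1}-\kappa<\nu\bar b,\qquad
 V_{l+1}+\kappa<\nu\bar b .$$
One can take $\kappa=(V_{l-1}-V_{l+1})/2$, or any large $\kappa$ if $z_{l+1}=0$. All our
strict inequalities hold on a closed neighborhood of $r$.

Apply Lemma \ref{tangency} to this neighborhood, and pass to a subsequence along which the
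exponents converge. Let $O_N$ be the resulting words. By Lemma \ref{products},
$V_j(O_N)<N\nu b_j$ for $k\le j\le M$ and large $N$. By concavity, the maximum of
$V_j(O)+j\kappa$ over $j\ne l$ is attained at $j=l\pm1$. Since $\tau_l=0$, inequality
\eqref{jensen} with $t=e^{\kappa N}$ and Lemma \ref{products} give $V_l(O_N)<N\nu\bar b$.
This proves the claim.

Start with any ordered step $O$ and any $b_k>V_k(O)>0$. As $V_M/M\to-\infty$, for large $M$
there is an attainable vector with this $b_k$ and with $b_M-b_k<-12(M-k)b_k$. Repeated
cyclic averaging of the inner entries converges to the arithmetic progression with the same
ends. After finitely many operations $b_{k+1}<-10b_k$, and then
$V_{k+1}<-10\nu b_k<-10V_k$. \qed

\subsection{Proof of Lemma \ref{nil}}
All steps of $E$ will have lengths proportional to a large number $n$, which is chosen
independently of $N$. The regular ones have the form \eqref{ray}, but now also
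$n_i=[\sigma_{i,T}n]$. So $\xi\to\xi^\infty$, and $\sigma_{i,T}\chi_T$ is added to the last
limit in \eqref{limits}. The limit $\bar v$ is evaluated at the Chebyshev map for a regular
step, and on $\MM$ for the fold step.

The \emph{ordering} of a step is the list of indices by decreasing $\bar v_i$. By
\eqref{scales}, every vector close to $(1,\dots,1)$ can be realized as $\bar v$ at our point
of $\CC$. So any ordering is available, for regular steps and for the fold step. We may also
prescribe a \emph{tie} between the places $j$ and $j+1$.

{\it The word $E$.} By Lemma \ref{foldlem}(3), a vector spanning $\ker Q^*$ has entries of
opposite signs with some indices $\iota',\iota$. Choose an ordering $\pi$ ending with
$\iota',\iota$. The first $k-1$ columns of $Q^*$ in this ordering are independent. So there
is an ordering $\pi^*$ of the rows for which the leading minors of sizes $1,\dots,k-1$ are
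non-zero. The word $E$ consists of the following steps.
\begin{itemize}
\item[(i)] An ordered step.
\item[(ii)] For each $j=1,\dots,k-2$, three regular steps. The first has the ordering
$1,\dots,k$ with a tie at the places $j,j+1$. The second has this ordering with $j$ and
$j+2$ exchanged. The third has the ordering $1,\dots,k$.
\item[(iii)] Regular steps whose orderings lead to $\pi$ by adjacent transpositions. They are
followed by a step with the ordering $\pi$ and a tie at the places $k-1,k$.
\item[(iv)] A fold step with the ordering $\pi^*$.
\item[(v)] Regular steps whose orderings lead from $\pi^*$ to $1,\dots,k$ by adjacent
transpositions, followed by an ordered step.
\end{itemize}

For $1\le j<k$, let $t_j$ be the difference of the two tied entries of $\bar v$ in the step
with a tie at the places $j,j+1$. It is a function of the exponents and vanishes at $r$. By
Lemma \ref{loops}(2), we can vary its differential over an open set without changing
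$\bar v$ at $r$. So we may assume that $t_1,\dots,t_{k-1}$ and $t_k=t$ are coordinates on
$\MM$. Fix a small cube $\{|t_j|\le\eps'\}$ on which all other inequalities in the orderings
persist, and the above minors of $Q^*$ remain non-zero.

{\it Periodic orbits.} Extend the $t_j$ to pure maps near $\MM$, so that together with
$\xi^*$ they are coordinates on the $(r,a)$-space. Fix a point of the cube. We look for the
map $(r,a,\eta)$, with these values of $t_j$, at which the fold step is applied.

The rest of the cyclic word is regular. Apply Lemma \ref{markov} to it, with the entering
$\eta$-coordinate produced by the fold step and with the exit coordinate $a$. This gives a
bounded entering coordinate $\tl a$ and an exit coordinate $\hat\eta=O(e^{-cn})$. Both are
holomorphic in $(r,a,\eta)$. The orbit closes up when
$$\xi(r,a,\eta)=\tl a/A,\qquad\eta=\hat\eta .$$
As $n\to\infty$ this system converges, uniformly in $N$, to the non-degenerate system
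$\xi^*=0$, $\eta=0$. So it has a real solution depending continuously on the point of the
cube. The map at the fold step tends to the corresponding point of $\MM$. The maps at the
other steps of $E$, except (i), tend to the Chebyshev map.

{\it Signs of the traces.} Fix $j\le k$ and consider the faces $t_j=\pm\eps'$. There every
step of $E$ has a well defined set $I$ of $j$ largest $\bar v_i$. Let $\partial_I$ and
$d\xi_I$ be the exterior products of the $\partial_{a_i}$ and of the $d\xi_i$, $i\in I$. By
\eqref{da},
\begin{equation}\label{rankone}
 \Lambda^jDR_s\Big/\prod_{i\in I}A_i=\partial_I\otimes d\xi_I+o(1)
\end{equation}
in the trace norm, as $n\to\infty$.

The steps of $O$ satisfy \eqref{rankone} with $I=\{1,\dots,j\}$ and with error
$O(1/K+e^{-cn_0})$. For them $d\xi_I(\partial_I)$ is positive and bounded away from $0$, by
Lemma \ref{Q}. So they map a fixed cone about $\partial_I$ into a much narrower one. Hence
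$\Lambda^jDR_O^N\,\partial_I$ lies in this narrow cone, and its length is comparable with
$\|\Lambda^jDR_O^N\|$. It follows that the $N$ blocks $O$, together with the two adjacent
steps of $E$, satisfy \eqref{rankone} up to a positive factor, just as one long ordered step
does. This is uniform in $N$.

Consequently, for large $n$ the sign of $\tau_j$ is the sign of a cyclic product of
$j\times j$ minors, provided that they are all non-zero. Each step contributes a minor of $Q$,
or of $Q^*$ for the fold step. Its rows are the set $I$ of that step, and its columns are the
set $I$ of the preceding step.

The minors of $Q$ which occur are non-zero by Lemma \ref{Q}, because the two sets differ in at
most one element. The minors of $Q^*$ of size at most $k-2$ are non-zero by the choice of
$\pi^*$; the larger ones are considered below. We now compare the two faces.

Let $j\le k-2$. Only the two minors involving the $j$-th tied step change. Let $q$ be the
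Schur complement in $Q$ of the first $j-1$ indices. Up to a positive factor, the product of
these two minors is $q_{j+2,j}\,q_{j,j}<0$ on one face, and $q_{j+2,j+1}\,q_{j+1,j}>0$ on the
other.

Let $j=k-1$. In a cyclic product we may replace minors by cofactors. The cofactors of $Q$ are
positive. On $\CC$, the cofactors of $Q^*$ along the last row of $\pi^*$ form a non-zero vector
of $\ker Q^*$. The two faces select its entries $\iota$ and $\iota'$, which have opposite
signs. These signs persist on the cube if it is small.

Let $j=k$. Then the product has the sign of $\det Q^*$, which is the sign of $t_k$.

Thus, for one large $n$ and all $N$, each $\tau_j$ has constant and opposite signs on the
faces $t_j=\pm\eps'$. By the Poincar\'e--Miranda Theorem, $\tau_1,\dots,\tau_k$ have a common
zero in the cube. \qed

\end{document}
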